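\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\CC{\mathbb C}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\ee{\mathbf e}\def\ep{\varepsilon}
\def\Im{\operatorname{Im}}
\newcommand{\avg}[1]{\langle #1\rangle}

\title[Whiskered tori]{Invariant whiskered tori by a parameterization method: the exact arithmetic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an {\sl a posteriori} theorem on whiskered invariant tori of analytic exact symplectic maps, and we determine the frequencies for which it holds. They are the zeros of a quantity $R(\omega)$, defined by cutting a cap off a convex body for each near resonance.

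With one frequency, $R(\omega)=0$ is the Bruno condition. With two or more it is strictly weaker. If $R(\omega)>0$, the theorem fails for generalized standard maps, and some of their Lindstedt series diverge.

For Diophantine frequencies, the factor $\kappa^4\delta^{-4\nu}$ in the smallness condition of Fontich, de la Llave and Sire is reduced to $\kappa^2\delta^{-2\nu-1}$.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to find all the frequencies for which an approximately invariant whiskered torus guarantees a true one nearby.

Let $F$ be an analytic exact symplectic map of a $2d$-dimensional manifold $\cM$, and let $\omega\in\RR^l$. An invariant torus of frequency $\omega$ is described by a solution $K:\TT^l\to\cM$ of
\begin{equation}\label{inv}
F(K(\theta))=K(\theta+\omega).
\end{equation}
It is whiskered if the directions other than the tangent ones and their symplectic conjugates are hyperbolic. We allow the Lagrangian case $l=d$.

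The main theorem of Fontich, de la Llave and Sire \cite{FLS} starts from an approximate solution $K_0$ of \eqref{inv} on a complex strip, subject to a spectral condition and a twist condition. If $\omega$ is Diophantine of type $(\kappa,\nu)$ and the error is small compared with $\kappa^{-4}\delta^{4\nu}$, it gives a true solution on a strip narrower by $6\delta$. The map need not be close to integrable, and the hyperbolic bundles need not be trivial or reducible.

We keep this setting and attach to $\omega$ a number $R(\omega)\in[0,\infty]$. Up to factors depending only on $l$, it is the width of analyticity that has to be given up however small the error is. We prove the following.
\begin{itemize}
\item The {\sl a posteriori} theorem holds for every loss $\delta\le1$ with $\delta>400R(\omega)$. For Diophantine $\omega$, the error only has to be small compared with $\kappa^{-2}\delta^{2\nu+1}$ (Theorem~\ref{existence}).
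\item It fails when $\delta$ is less than a fixed multiple of $R(\omega)$ (Theorem~\ref{converse}). Hence it holds for all small $\delta$ if and only if $R(\omega)=0$.
\item Bruno vectors have $R(\omega)=0$. For each $l\ge2$, so do some vectors which are not Bruno (Section~\ref{sec:appl}).
\end{itemize}
The converse concerns the theorem as we state it, with a threshold independent of the complex domain, and also the convergence of Lindstedt series. We do not construct a single real map near an integrable one that has no torus of frequency $\omega$ at all.

The later {\sl a posteriori} theorems for whiskered tori \cite{LS,CCL,FHM} assume Diophantine frequencies. Near integrable systems, lower dimensional tori are known to persist under the Bruno condition \cite{R01,G}. For $l=1$, Bounemoura \cite{B} deduced from the work of Yoccoz that this condition is optimal. For more frequencies the optimal condition has remained unknown, also in the simpler problem of linearization on the torus; see \cite{AC,B,CLGMM}.

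The closest earlier work is that of Argentieri and Corsi \cite{AC}. They linearize analytic diffeomorphisms of $\TT^l$ under a sufficient ``weak Bryuno'' condition, and show that it is strictly weaker than Bruno's for $l=2$. The idea of letting the loss of analyticity depend on the direction is theirs, and so is the pattern of resonances in Section~\ref{sec:example}. Their condition implies $R(\omega)=0$ (Proposition~\ref{weak}); we do not know whether the two differ. What is new here is the passage to symplectic maps and whiskered tori and, above all, a condition which is proved to be necessary. To our knowledge, both Theorem~\ref{existence} beyond the Bruno class and Theorem~\ref{converse} for $l\ge2$ are new even for Lagrangian tori.

Several other tools are borrowed. The frame along the torus comes from \cite{LGJV,FLS}. Making the tangent correction by composition, and weighting the components of the error differently, are due to Villanueva \cite{V} and to Figueras and Haro \cite{FH}, who obtained the factor $\kappa^2\delta^{-2\nu-1}$ for Lagrangian tori. Leaving the worst modes unsolved and reducing them by shrinking the domain is a device of R\"ussmann and of renormalization schemes; see \cite{P,CLGMM}. The converse starts from the semi-standard limit of the standard map and the positivity of its series \cite{GP,D,BM}.

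\section{Definitions and notations}

We take $\TT^l=\RR^l/2\pi\ZZ^l$. Norms of vectors are Euclidean, and $B$ is the closed unit ball of $\RR^l$.

\subsection{Frequency vectors}

A \emph{body} is a non-empty compact convex set $Y=-Y\subset\RR^l$. Its support function is $h_Y(x)=\max_{y\in Y}x\cdot y$. The support functions of bodies are exactly the even, convex, positively homogeneous functions on $\RR^l$. Sums and inclusions of bodies correspond to sums and inequalities of support functions.

All frequencies are assumed non-resonant: $k\cdot\omega\notin2\pi\ZZ$ for $k\in\ZZ^l\setminus\{0\}$. For such $k$ and for $n\ge0$ we put
\[
L(k)=-\log|\sin(k\cdot\omega/2)|\ge0,\qquad S_n=\{k:\ 2^n\le L(k)<2^{n+1}\}.
\]
Thus $|e^{ik\cdot\omega}-1|=2e^{-L(k)}$.

\begin{defi}\label{width}
The \emph{resonance width} $R(\omega)\in[0,\infty]$ is the infimum of the $\rho>0$ for which there are an integer $n_*$ and bodies $\rho B\supset G_{n_*}\supset G_{n_*+1}\supset\cdots$ such that
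\begin{equation}\label{caps}
h_{G_n}(k)-h_{G_{n+1}}(k)\ge2^n\qquad\text{for all } n\ge n_*,\ k\in S_n .
\end{equation}
\end{defi}

So each $k$ removes caps of depth about $L(k)/|k|$ in the directions $\pm k$. If the $G_n$ are required to be balls, one recovers the Bruno condition
\begin{equation}\label{bruno}
\sum_{m\ge0}2^{-m}\max_{0<|k|\le2^m}L(k)<\infty;
\end{equation}
see Proposition~\ref{pro:bruno}. We call $\omega$ \emph{Diophantine of type} $(\kappa,\nu)$, where $\nu\ge l$, if $\operatorname{dist}(k\cdot\omega/2\pi,\ZZ)\ge\kappa^{-1}|k|^{-\nu}$ for all $k\ne0$.

\subsection{Function spaces}

For a body $Y$ let $D(Y)=\{\theta\in\CC^l/2\pi\ZZ^l:\Im\theta\in Y\}$. When $Y$ has interior points, a function \emph{on} $D(Y)$ is continuous there and holomorphic inside, and $\|f\|_Y$ is its supremum norm. Its Fourier coefficients and the exponentials satisfy
\begin{equation}\label{fourier}
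|\hat f_k|\le\|f\|_Ye^{-h_Y(k)},\qquad\|e^{ik\cdot\theta}\|_Y=e^{h_Y(k)}.
\end{equation}
We write $\avg f=\hat f_0$ and $f^\pm(\theta)=f(\theta\pm\omega)$.

\section{Setting of the problem and results}

\subsection{Geometric setup}

Let $\cM$ be the complexification of $\TT^m\times\RR^{2d-m}$. Differences of nearby points are taken in the universal cover. On an open set $\cU\subset\cM$ we are given a holomorphic symplectic form $\Omega=d\alpha$, with $\Omega_z(v,w)=v^\top J(z)w$. We are also given a holomorphic map $F:\cU\to\cM$ which is exact symplectic, that is, $F^*\alpha-\alpha$ is exact where it is defined. (We only use that this form is closed and that its pull-backs to $\TT^l$ by our approximate solutions are exact.) We assume that $DF$, $D^2F$, $J$, $DJ$ and $J^{-1}$ are bounded on $\cU$.

Given $K:D(Y)\to\cU$, we write $X=DK$ and $\cA=DF\circ K$, and we abbreviate $J\circ K$ to $J$. For $n\ge0$ let
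\[
\cA^{(n)}(\theta)=\cA(\theta+(n-1)\omega)\cdots\cA(\theta),\qquad\cA^{(-n)}(\theta)=\cA^{(n)}(\theta-n\omega)^{-1}.
\]

\begin{defi}\label{ND}
The map $K$ is \emph{non-degenerate} on $D(Y)$ if $\cA$ and $X^\top X$ are invertible there and the following hold.
\begin{itemize}
\item {\sl Spectral condition.} There are complementary projections $\Pi^s,\Pi^c,\Pi^u$ on $D(Y)$, each satisfying $\cA\Pi=\Pi^+\cA$, and $\Pi^c$ has rank $2l$. For some $C_h$ and $\mu<1\le\bar\mu$ with $\mu\bar\mu<1$, and for all $n\ge0$,
\[
\|\cA^{(n)}\Pi^s\|_Y,\ \|\cA^{(-n)}\Pi^u\|_Y\le C_h\mu^n,\qquad\|\cA^{(\pm n)}\Pi^c\|_Y\le C_h\bar\mu^n .
\]
\item {\sl Twist condition.} The matrix $\avg A$ is invertible, where
\[
P=X(X^\top X)^{-1},\qquad V=\Pi^cJ^{-1}P,\qquad A=(P^+)^\top(\cA V-V^+).
\]
\end{itemize}
The \emph{data} of $K$ are $l,d,C_h,\mu,\bar\mu$, the above bounds on $F$ and $J$, and upper bounds for the norms of $X$, $P$, $\cA^{-1}$ and $\avg A^{-1}$.
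\end{defi}

\begin{remark}\label{twist}
In \cite{FLS} the matrix $A$ is written with $J^{-1}P$ in place of $V$, because the columns of $J^{-1}P$ are taken there to be center vectors. When they are, the two definitions agree. On an invariant torus this happens only if the hyperbolic bundles are orthogonal to the torus in the Euclidean metric, so in general the projection is needed.
\end{remark}

\subsection{The existence theorem}

\begin{thm}\label{existence}
Let $400R(\omega)<\delta\le1$. There is $\gamma=\gamma(\omega,\delta)\ge1$ with the following property.

Let $Y$ be any body, and let $K_0$ be non-degenerate on $D(Y+\delta B)$. Assume that $\cU$ contains the $r$-neighborhood of the range of $K_0$, and put $\ep=\|F\circ K_0-K_0^+\|_{Y+\delta B}$. There is a constant $C$, depending only on the data of $K_0$, such that if
\begin{equation}\label{small}
C\gamma^2\delta^{-1}\ep<1,\qquad C\gamma^2\ep<r,
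\end{equation}
then \eqref{inv} has a solution $K_\infty$ which is non-degenerate on $D(Y_\infty)$, $Y_\infty=Y+\frac\delta4B$, and
\begin{equation}\label{close}
\|K_\infty-K_0\|_{Y_\infty}+\delta\|DK_\infty-DK_0\|_{Y_\infty}\le C\gamma^2\ep .
\end{equation}
The solution is real if $\alpha$, $F$ and $K_0$ are real. If $F$, $K_0$ and the projections depend holomorphically on parameters, and the hypotheses hold uniformly, then $K_\infty$ is holomorphic in the parameters.

If $\omega$ is Diophantine of type $(\kappa,\nu)$, one can take $\gamma=\kappa\delta^{-\nu}$, with $C$ depending also on $\nu$.
\end{thm}

For Diophantine $\omega$ and $Y$ a cube, this contains the main theorem of \cite{FLS}, with the twist understood as in Remark~\ref{twist}. The second condition in \eqref{small} and the bound on $K_\infty-K_0$ are the same as there. The first condition replaces $C\kappa^4\delta^{-4\nu}\ep<1$.

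\subsection{Necessity of the arithmetic condition}

On $\TT^l\times\RR^l\times\RR^{d-l}\times\RR^{d-l}$, with $\alpha=p\,dx+z_u\,dz_s$, consider the exact symplectic maps
\[
F_\Psi(x,p,z_s,z_u)=\big(x+p+\nabla\Psi(x),\ p+\nabla\Psi(x),\ z_s/2,\ 2z_u\big).
\]
If $\Psi$ is $C^3$-small, then $K_0(\theta)=(\theta,\omega,0,0)$ is non-degenerate with data independent of $\Psi$, and its error has the size of $\nabla\Psi$. If a solution of \eqref{inv} has first component $\theta+u(\theta)$, then
\begin{equation}\label{EL}
u^+-2u+u^-=\nabla\Psi(\theta+u).
\end{equation}

\begin{thm}\label{converse}
There is $c_l>0$, depending only on $l$, such that the following hold whenever $0<c_l\delta<R(\omega)$.
\begin{enumerate}
\item[(a)] For every $\ep>0$ there are a body $Y$ with interior points and a real analytic $\Psi$ with $\|\Psi\|_{Y+\delta B}\le\ep$ with this property: for no real analytic solution $u$ of \eqref{EL} does $\theta+u(\theta)$ extend to a holomorphic map from the interior of $D(Y)$ to $D(Y+\delta B)$.
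\item[(b)] There are real analytic $\Psi_1,\Psi_2$ on $D(\delta B)$ such that \eqref{EL} with $\Psi=t_1\Psi_1+t_2\Psi_2$ has no solution which is analytic in $(t,\theta)$ near $\{0\}\times\TT^l$ and vanishes at $t=0$. In other words, the Lindstedt series diverges.
\end{enumerate}
\end{thm}

\begin{cor}
For any $d\ge l\ge1$ the following are equivalent:
\begin{enumerate}
\item $R(\omega)=0$;
\item for every $\delta\in(0,1]$ there is $\gamma$ such that, for all real $\alpha,F,K_0$ and all $Y$ as in Theorem~\ref{existence}, \eqref{small} implies the existence of a real solution satisfying \eqref{close};
\item the Lindstedt series of \eqref{EL} with $\Psi=t_1\Psi_1+t_2\Psi_2$ converges for all real analytic $\Psi_1,\Psi_2$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{existence}, (1) implies (2) and (3). If $R(\omega)>0$, choose $\delta\le1$ with $c_l\delta<R(\omega)$. Then (b) contradicts (3). Statement (2) with loss $\delta/4$ and $r=\delta/4$, applied to $F_\Psi$, contradicts (a) for small $\ep$.
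\end{proof}

\section{The linearized operator and the Newton step}

Fix a set $Z=-Z\subset\ZZ^l\setminus\{0\}$ of modes which will be left unsolved, and define
\[
\cP f=\sum_{k\in Z}\hat f_ke^{ik\cdot\theta},\qquad\cS f=\sum_{k\notin Z\cup\{0\}}\frac{\hat f_k\,e^{ik\cdot\theta}}{e^{ik\cdot\omega}-1}.
\]
Then
\begin{equation}\label{cohom}
(\cS f)^+-\cS f=\cS(f^+-f)=f-\avg f-\cP f .
\end{equation}
Given $0<\sigma\le1\le\gamma$ and $\eta\ge0$, we write $Y\succ Y'$ if $Y\supset Y'+\sigma B$ and, for all $f$ on $D(Y)$,
\[
\|\cS f\|_{Y'}\le\gamma\|f\|_Y,\qquad\|\cP f\|_{Y'}\le\eta\|f\|_Y .
\]
The error of $K$ and its component conjugate to the torus are
\[
E=F\circ K-K^+,\qquad g=(X^\top J)^+E .
\]
This section is devoted to the following result.

\begin{lem}\label{step}
Let $Y^0\succ Y^1\succ\dots\succ Y^5$. Let $K$ be non-degenerate on $D(Y^0)$, and assume that $\cU$ contains the $r/2$-neighborhood of its range. Suppose that
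\[
\|E\|_{Y^0}\le\gamma\epsilon,\qquad\|g\|_{Y^0}\le\epsilon,
\]
and put $\tau=\gamma^2\sigma^{-1}\epsilon+\gamma\eta$. There is $C_1\ge1$, depending only on the data of $K$, such that if $C_1\tau\le1$ and $C_1\gamma^2\epsilon\le r$, then there is $\tilde K$ on $D(Y^5)$, with errors $\tilde E$ and $\tilde g$, satisfying
\begin{gather*}
\|\tilde K-K\|_{Y^5}+\sigma\|D\tilde K-DK\|_{Y^5}\le C_1\gamma^2\epsilon,\\
\|\tilde E\|_{Y^5}\le C_1\tau\gamma\epsilon,\qquad\|\tilde g\|_{Y^5}\le C_1\tau\epsilon .
\end{gather*}
\end{lem}

In the proof, the constants in $O(\cdot)$ depend only on the data, and ``on $Y^i$'' means on $D(Y^i)$. We put $\lambda=\tau/\gamma$, so that
\[
\gamma\epsilon\le\gamma\epsilon/\sigma\le\lambda\le\tau,\qquad\eta\le\lambda,\qquad\lambda\gamma\epsilon=\tau\epsilon .
\]
The condition on $r$ keeps the segments used below inside $\cU$. By Cauchy's estimate, $DE=O(\lambda)$ on $Y^1$. Differentiating the definition of $E$, and using $F^*\Omega=\Omega$, we get
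\begin{equation}\label{basic}
\cA X=X^++O(\lambda),\qquad\cA^\top J^+\cA=J+O(\lambda)\qquad\text{on }Y^1 .
\end{equation}

\subsection{Solving the linearized equation on the hyperbolic subspaces}

Let $\Pi^h=\Pi^s+\Pi^u$. On each $Y^i$ the equation
\begin{equation}\label{hyp}
\cA\Delta-\Delta^+=-(\Pi^h)^+f,\qquad\Pi^h\Delta=\Delta,
\end{equation}
has exactly one bounded solution, and $\|\Delta\|_{Y^i}=O(\|f\|_{Y^i})$. Indeed, iterating the stable part backward and the unstable part forward gives the geometrically convergent series
\[
\Delta(\theta)=\sum_{n\ge0}(\cA^{(n)}\Pi^sf^-)(\theta-n\omega)-\sum_{n\ge1}(\cA^{(-n)}\Pi^uf^-)(\theta+n\omega).
\]

\subsection{Geometric considerations}

\subsubsection{Skew-orthogonality}
By \eqref{basic}, $\Pi^hX$ solves \eqref{hyp} with $f=O(\lambda)$. Hence $\Pi^hX=O(\lambda)$ on $Y^1$.

Let $v$ be a stable vector and $w$ a center vector at $\theta$, and put
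\[
a_n=(\cA^{(n)}v)^\top J(\theta+n\omega)\,\cA^{(n)}w .
\]
Then $a_n\to0$, and \eqref{basic} gives $a_{n+1}-a_n=O(\lambda(\mu\bar\mu)^n|v||w|)$. So $v^\top Jw=O(\lambda|v||w|)$. The same holds for unstable $v$, using negative $n$. Since $X^\top P=I$, we conclude that
\begin{equation}\label{orth}
\Pi^hX=O(\lambda),\quad X^\top J\Pi^h=O(\lambda),\quad X^\top JV=I+O(\lambda)\qquad\text{on }Y^1 .
\end{equation}

\subsubsection{Consequences of exactness}
Let $K_t=K^++tE$, and consider the one-form on $D(Y^1)$ with coefficients
\[
\zeta=\int_0^1DK_t^\top J(K_t)E\,dt=g+O(\tau\epsilon).
\]
By Cartan's formula, $(F\circ K)^*\alpha-(K^+)^*\alpha+\zeta$ is exact. As $F$ is exact symplectic, it follows that
\[
\zeta=(K^+)^*\alpha-K^*\alpha+\text{an exact form}.
\]
Taking averages gives $\avg\zeta=0$. Taking exterior derivatives shows that the matrix $\Lambda=X^\top JX$ of $K^*\Omega$ satisfies $\Lambda^+-\Lambda=O(\epsilon/\sigma)$ on $Y^2$. Moreover $\Lambda=O(1)$, and $\avg\Lambda=0$ because $K^*\Omega$ is exact. By \eqref{cohom}, $\Lambda=\cS(\Lambda^+-\Lambda)+\cP\Lambda$. Therefore
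\begin{equation}\label{iso}
\avg g=O(\tau\epsilon),\qquad X^\top JX=O(\lambda)\quad\text{on }Y^3 .
\end{equation}

\subsubsection{A basis of the center subspace}
We work on $Y^3$. By \eqref{orth} and \eqref{iso}, the $2d\times2l$ matrix $M=(\Pi^cX,V)$ satisfies
\[
M^\top JM=\begin{pmatrix}0&I\\-I&V^\top JV\end{pmatrix}+O(\lambda).
\]
This matrix has a bounded inverse if $C_1$ is large. Since $\Pi^c$ has rank $2l$, every center vector can be written as $w=Xa+Vb+O(\lambda|w|)$ with $a,b=O(|w|)$. Multiplication by $X^\top J$ determines $b$, and then multiplication by $P^\top$ determines $a$, both up to $O(\lambda|w|)$. Using \eqref{orth} again, we obtain
\begin{equation}\label{frame}
\Pi^c=XQ+VX^\top J+O(\lambda),\qquad Q:=P^\top(\Pi^c-VX^\top J).
\end{equation}
The columns of $\cA V$ are center vectors at $\theta+\omega$, and $(X^\top J)^+\cA V=I+O(\lambda)$ by \eqref{basic} and \eqref{orth}. So \eqref{frame} gives
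\begin{equation}\label{reduc}
\cA V=X^+A+V^++O(\lambda).
\end{equation}

\subsection{Solving the linearized equation on the center subspace}

Define
\[
v=\cS g-\avg A^{-1}\avg{A\,\cS g+Q^+E},\qquad b=Av+Q^+E .
\]
Then $\avg b=0$. On $Y^1$ we have $v,b=O(\gamma\epsilon)$, and $v^+-v=g+O(\tau\epsilon)$ by \eqref{cohom} and \eqref{iso}.

Let $\Delta$ solve \eqref{hyp} with $f=E$, and put $K'=K+Vv+\Delta$ and $X'=DK'$. Then $K'-K=O(\gamma\epsilon)$ on $Y^1$, and $X'=X+O(\lambda)$ on $Y^2$. Consequently
\begin{equation}\label{isoprime}
D^2K'=O(1/\sigma),\qquad X'^\top J(K')X'=O(\lambda)\qquad\text{on }Y^3 .
\end{equation}
Taylor's formula, \eqref{frame} and \eqref{reduc} give, on $Y^3$,
\begin{equation}\label{tangent}
\begin{split}
F\circ K'-K'^+&=(\Pi^c)^+E+\cA Vv-V^+v^++O(\gamma^2\epsilon^2)\\
&=X^+(Q^+E+Av)+V^+(g+v-v^+)+O(\tau\epsilon)\\
&=X'^+b+O(\tau\epsilon).
\end{split}
\end{equation}

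The main term is tangent to the torus, and we remove it by a change of parameter. Let $\xi=\cS b$, which is $O(\gamma^2\epsilon)$ on $Y^2$. For $C_1$ large we have $|\xi|\le\sigma$, so $\Phi(\theta)=\theta+\xi(\theta)$ maps $D(Y^4)$ into $D(Y^3)$, and $D\Phi=O(1)$ there. We set
\[
\tilde K=K'\circ\Phi .
\]
Then $\tilde K-K=O(\gamma^2\epsilon)$ on $Y^4$. With Cauchy's estimate, this gives the first conclusion of Lemma~\ref{step}.

\subsection{Estimates of the new error}

We work on $Y^4$. Let $\beta=\xi^+-\xi=b-\cP b=O(\gamma\epsilon)$. Then $\tilde K^+=K'^+\circ(\Phi+\beta)$, and the segment from $\Phi$ to $\Phi+\beta=\Phi^+-\omega$ lies in $D(Y^3)$ by convexity. By \eqref{isoprime}, \eqref{tangent} and Taylor's formula,
\begin{equation}\label{newE}
\tilde E=(X'^+\circ\Phi)\,\tilde b+O(\tau\epsilon),\qquad\tilde b=b\circ\Phi-b+\cP b .
\end{equation}
Here $\tilde b=O(\gamma^3\sigma^{-1}\epsilon^2+\eta\gamma\epsilon)=O(\tau\gamma\epsilon)$, which is the required bound on $\tilde E$. Next,
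\[
D\tilde K^+=\big(X'^+\circ\Phi+O(\lambda)\big)D\Phi^+,\qquad J(\tilde K^+)=J(K'^+\circ\Phi)+O(\lambda).
\]
By \eqref{isoprime}, it follows that $(D\tilde K^+)^\top J(\tilde K^+)(X'^+\circ\Phi)=O(\lambda)$. So \eqref{newE} gives $\tilde g=O(\lambda\tau\gamma\epsilon+\tau\epsilon)=O(\tau\epsilon)$. This proves Lemma~\ref{step}. \qed

\section{Iteration of the Newton step and convergence}

In this section we prove Theorem~\ref{existence}.

\subsection{Change of the non-degeneracy conditions}

We use the stability of exponential splittings \cite{Co}, \cite[Section 5.2]{FLS} in the following form. Suppose that $\cA$ satisfies the spectral condition on $D(Y')$ and that $t=\|\tilde\cA-\cA\|_{Y'}$ is small. Then $\tilde\cA$ satisfies it too, and the projections change by $O(t)$. The allowed size of $t$ and all the new constants depend only on $C_h,\mu,\bar\mu$ and $\|\cA^{\pm1}\|_{Y'}$. The new projections are obtained by a contraction argument, which preserves reality and holomorphic dependence on parameters.

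The matrices $P,V,A$ are Lipschitz functions of $K$, $DK$ and $\Pi^c$. So there is $c>0$, depending only on the data of $K_0$, such that if $Y'\subset Y+\delta B$ and
\begin{equation}\label{nbhd}
\|K-K_0\|_{Y'}\le\min(c,r/2),\qquad\|DK-DK_0\|_{Y'}\le c,
\end{equation}
then $K$ is non-degenerate on $D(Y')$ with uniform data. Lemma~\ref{step} applies to all such $K$ with a single constant $C_1$.

\subsection{Choice of the domains}

Take bodies $G_n\subset\frac\delta{400}B$ as in Definition~\ref{width}, with support functions $h_n\downarrow h_\infty$. For $t\ge2^{n_*+1}$ put $w_n(t)=\max(0,1-2^{-n-1}t)$ and
\[
H_t=h_\infty+\sum_{n\ge n_*}w_n(t)(h_n-h_{n+1})=\sum_{n>n_*}\big(w_n(t)-w_{n-1}(t)\big)h_n .
\]
The last expression is a convex combination of the $h_n$, so $H_t$ is the support function of a body $G(t)\subset\frac\delta{400}B$. The first expression shows that $H_t$ is non-increasing in $t$. Keeping only the term for which $k\in S_n$, we get from \eqref{caps} that
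\begin{equation}\label{rate}
H_s(k)-H_t(k)\ge(t-s)/2\qquad\text{if }2^{n_*+1}\le s<t\le L(k).
\end{equation}

For $N_0$ large and $j\ge0$ define
\begin{gather*}
N_j=(3/2)^jN_0,\qquad q_j=e^{N_j},\qquad\sigma_j=2^{-j}\delta/40,\\
Z_j=\{k:L(k)\ge N_{j+1}\},\qquad Y_j=Y+\tfrac\delta4(1+2^{-j})B+200\,G(N_j).
\end{gather*}
Then $Y_\infty\subset Y_j\subset Y+\delta B$. Let $Y_j^i=(1-\frac i5)Y_j+\frac i5Y_{j+1}$ for $0\le i\le5$. From $Y_j^i$ to $Y_j^{i+1}$ the support function drops by at least $\sigma_j|\cdot|$. By \eqref{rate}, at $k\in Z_j$ it drops by at least $\sigma_j|k|+10N_j$.

Choose $q_*=q_*(\omega,\delta)\ge\exp(2^{n_*+1})$ so that $q_0\ge q_*$ implies $\sum_ke^{-\sigma_j|k|}\le q_j^{1/2}$ for all $j$. For $k\notin Z_j\cup\{0\}$ we have $|e^{ik\cdot\omega}-1|^{-1}\le q_j^{3/2}$. Hence \eqref{fourier} shows that $Y_j^0\succ\dots\succ Y_j^5$, with the set $Z_j$ and the constants
\[
\sigma_j,\qquad\gamma_j=q_j^2,\qquad\eta_j=q_j^{-9}.
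\]
We fix $q_0=4C_1q_*$. The constant of Theorem~\ref{existence} will be $\gamma=q_*^5$.

In the Diophantine case we omit the term $200\,G(N_j)$ and take $Z_j=\emptyset$ and $\eta_j=0$. R\"ussmann's estimate \cite{R76}, \cite[Proposition 4.4]{FLS} says that $\cS$ then has norm at most $C(l,\nu)\kappa\sigma^{-\nu}$ from a strip to one narrower by $\sigma$. We apply it to translated strips whose bases are cubes inscribed in the balls $y+\sigma_jB$, $y\in Y_j^{i+1}$. This allows $\gamma_j=C(l,\nu)\kappa\sigma_j^{-\nu}$.

\subsection{Convergence of the scheme}

At the start, the bounds on $E$ and $g$ in Lemma~\ref{step} hold with some $\epsilon_0=O(\ep)$. Define
\[
t_j=\gamma_j^2\sigma_j^{-1}\epsilon_j,\qquad\tau_j=t_j+\gamma_j\eta_j,\qquad\epsilon_{j+1}=C_1\tau_j\epsilon_j .
\]
In the general case, $t_{j+1}=2C_1q_j^2(t_j+q_j^{-7})t_j$. If $C$ is large, \eqref{small} gives $t_0\le q_0^{-6}$. If $t_j\le q_j^{-6}$, then
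\[
t_{j+1}\le4C_1q_j^{-4}t_j\le q_j^{-3}t_j\le q_{j+1}^{-6}.
\]
In the Diophantine case, $t_{j+1}=2^{2\nu+1}C_1t_j^2$. So in both cases \eqref{small} implies $C_1\tau_j\le1$ and $t_j\le2^{-j}t_0$, with $t_0=O(\gamma^2\delta^{-1}\ep)$.

Apply Lemma~\ref{step} repeatedly to produce $K_j$ on $D(Y_j)$. Since $\gamma_j$ increases, the error bounds obtained at one step are those needed at the next. Step $j$ changes $K$ by at most $C_1\sigma_jt_j$ and $DK$ by at most $C_1t_j$. The sums of these bounds are $O(\gamma^2\ep)$ and $O(\gamma^2\delta^{-1}\ep)$. Hence, for $C$ large, \eqref{nbhd} and $C_1\gamma_j^2\epsilon_j\le r$ hold at every step.

The $K_j$ therefore converge on $D(Y_\infty)$ to a non-degenerate map satisfying \eqref{close}. It solves \eqref{inv}, because the error of $K_j$ is at most $\gamma_j\epsilon_j\le t_j\to0$. Every operation we used preserves reality and holomorphic dependence on parameters. This proves Theorem~\ref{existence}. \qed

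\section{Proof of the necessity theorem}

We use potentials whose harmonics lie in a narrow cone. For them, the formal solution of \eqref{EL} has no cancellations. If its coefficients are bounded, their logarithms can be used to build the bodies of Definition~\ref{width}.

For a unit vector $\ee$ and $0<\epsilon\le1$, put
\[
\cC=\{x\in\RR^l:\ x\cdot\ee\ge\tfrac{\sqrt3}2|x|\},\qquad\Gamma=\cC\cap\ZZ^l\setminus\{0\},
\]
\[
W(x)=\sum_{m\in\Gamma}w_me^{im\cdot x},\qquad w_m=\epsilon\,e^{-2\delta\,\ee\cdot m}.
\]
For $\Psi=W$ and $u=-i\sum_{k\in\Gamma}U_ke^{ik\cdot\theta}$, equation \eqref{EL} reads
\begin{equation}\label{rec}
4e^{-2L(k)}U_k=\sum_{s\ge0}\frac1{s!}\sum_{\substack{m+k_1+\dots+k_s=k\\ m,k_i\in\Gamma}}w_m\,m\prod_{i=1}^s(m\cdot U_{k_i}).
\end{equation}
The sums are finite and determine $U_k$ by induction on $\ee\cdot k$.

\begin{pro}\label{key}
There is $c_l$ with the following property. If for every $\ee$ there is $\epsilon\in(0,1]$ for which the $U_k$ are bounded, then $R(\omega)\le c_l\delta$.
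\end{pro}

\subsection{Strong resonances are sparse}

Let $S'_n=\{k\in S_n:|k|<4^n\}$. The bodies $2^{1-n}B$ satisfy \eqref{caps} on $S_n\setminus S_n'$. Since sequences of bodies can be added, only the sets $S_n'$ affect $R(\omega)$.

\begin{lem}\label{sparse}
The set $\{n:S'_n\ne\emptyset\}$ is finite, or it is a union of $2l$ increasing sequences, in each of which the ratio of consecutive terms tends to infinity.
\end{lem}

\begin{proof}
Let $n_1<n_2<\cdots$ be its elements. It suffices to show that $n_{i+2l}/n_i\to\infty$. Choose $k_j\in S'_{n_{i+2j}}$ for $0\le j\le l$, and let $H=4^{n_{i+2l}}$. By Cramer's rule and Hadamard's inequality, there is a non-trivial integer relation $\sum c_jk_j=0$ with $|c_j|\le H^l$.

Let $\beta_j\in[-\pi,\pi]$ be congruent to $k_j\cdot\omega$ modulo $2\pi$. Then $2e^{-L(k_j)}\le|\beta_j|\le\pi e^{-L(k_j)}$. Also $L(k_0)\ge2^{n_i}$ and $L(k_{j+1})-L(k_j)\ge2^{n_i}$.

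Suppose that $\pi(l+1)H^l<\exp(2^{n_i})$. Then $\sum c_j\beta_j$ lies in $2\pi\ZZ$ and has modulus less than $1$, so it vanishes. But its first non-zero term is larger in modulus than the sum of the others. This contradiction shows that $\pi(l+1)4^{l\,n_{i+2l}}\ge\exp(2^{n_i})$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

If the set in Lemma~\ref{sparse} is finite, then $R(\omega)=0$. Otherwise fix one of the $2l$ sequences and call it $\cN$. Fix also $\ee$ and the corresponding $\epsilon$. In Steps 1 and 2, the constants $C$ may depend on everything except $n$ and $k$.

\smallskip
{\bf Step 1. Superadditivity.} Two vectors of $\cC$ make an angle of at most $\pi/3$. By induction, every term in \eqref{rec} belongs to $\cC$, and $U_k\in\cC\setminus\{0\}$. Put
\[
a=\log(64/\epsilon),\qquad f(k)=\log|U_k|+2\delta\,\ee\cdot k-a .
\]
Take the scalar product of \eqref{rec} with $\ee$ and keep a single term. Since $m\cdot\ee\ge\frac12$ and $m\cdot U_{k_i}\ge\frac12|U_{k_i}|$, we find
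\begin{equation}\label{oneterm}
f(k)\ge2L(k)+(s-2)a+\sum_{i=1}^sf(k_i)\qquad\text{if }k=m+\sum_{i=1}^sk_i,\quad s\le2 .
\end{equation}
Fix $m_0\in\Gamma$. Repeated use of the case $s=2$, $m=m_0$ gives, for every $s\ge1$,
\begin{equation}\label{super}
f\big(k_1+\dots+k_s+(s-1)m_0\big)\ge f(k_1)+\dots+f(k_s).
\end{equation}
By hypothesis, $f(k)\le2\delta\,\ee\cdot k+C$. Taking all the $k_i$ equal in \eqref{super} and letting $s\to\infty$, we obtain
\begin{equation}\label{upper}
f(k)\le2\delta\,\ee\cdot(k+m_0).
\end{equation}
Finally, let $k,k_1,\dots,k_s\in\Gamma$, with $s\ge0$, be such that $x=k-\sum(k_i+m_0)\in\cC$. Then
\begin{equation}\label{gain}
f(k)\ge2L(k)-2a+\sum_{i=1}^sf(k_i).
\end{equation}
For $s=0$ this is \eqref{oneterm}. For $s\ge1$, combine \eqref{super} with the one-factor case of \eqref{oneterm}, taking $m=m_0+x$.

\smallskip
{\bf Step 2. Concave functions on the cone.} Let $\cC'=\{x:x\cdot\ee\ge0.9|x|\}$. Let $\Sigma_n$ be the union of the finite sets $S'_{n'}\cap\cC'$ over $n'\in\cN$, $n'<n$. For $x\in\cC$ define
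\[
\phi_n(x)=\max\Big\{\sum_{p\in\Sigma_n}t_pf(p):\ t_p\ge0,\ \ x-\sum_{p\in\Sigma_n}t_p(p+m_0)\in\cC\Big\}.
\]
These functions are concave and positively homogeneous. By \eqref{upper},
\[
0\le\phi_n(x)\le\phi_{n+1}(x)\le2\delta|x| .
\]
We claim that for all large $n\in\cN$,
\begin{equation}\label{jump}
\phi_{n+1}(k)-\phi_n(k)\ge2^n\qquad\text{for }k\in S'_n\cap\cC'.
\end{equation}

Take a maximizer $(t_p)$ for $\phi_n(k)$, and apply \eqref{gain} with $\lfloor t_p\rfloor$ copies of each $p$. Let $n'$ be the predecessor of $n$ in $\cN$. By \eqref{upper} and Lemma~\ref{sparse}, the rounding loses at most
\[
\sum_{p\in\Sigma_n}\max(f(p),0)\le C4^{(l+1)n'}=o(2^n).
\]
Since $L(k)\ge2^n$, we get $f(k)\ge\phi_n(k)+2^{n+1}-o(2^n)$.

On the other hand, $\cC'$ is narrower than $\cC$, so there is $C_0$ such that $s=C_0/|k|$ satisfies $sk-(1-s)m_0\in\cC$ whenever $s\le1$. We do have $s\le1$ for large $n$, because $\omega$ is non-resonant. So $t_k=1-s$, with the other $t_p$ equal to zero, is admissible for $\phi_{n+1}(k)$. By \eqref{upper},
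\[
\phi_{n+1}(k)\ge(1-s)f(k)\ge f(k)-C .
\]
This proves \eqref{jump}.

\smallskip
{\bf Step 3. Support functions.} Let $\chi:\RR^l\setminus\{0\}\to[0,1]$ be a fixed smooth function of $x\cdot\ee/|x|$, equal to $1$ on $\cC'$ and to $0$ where $x\cdot\ee\le0.88|x|$.

The concave function $\phi_n$ lies between $0$ and $2\delta|x|$ on $\cC$. So its supergradients $y$ at points of the support of $\chi$ satisfy $|y|\le C'\delta$, with $C'$ absolute. By homogeneity, $\phi_n(x)=\inf_yy\cdot x$ on that support. Therefore
\[
\psi_n(x):=C''\delta|x|-\chi(x)\phi_n(x)=\sup_y\big(C''\delta|x|-\chi(x)\,y\cdot x\big).
\]
The Hessians of $|x|$ and of $\chi(x)\,y\cdot x$ annihilate $x$. On $x^\perp$, the first is $|x|^{-1}I$ and the second is $O(\delta/|x|)$. So, for $C''=C''(l)$ large, every function in the supremum is non-negative and convex, and so is $\psi_n$.

Now choose finitely many $\ee$ whose cones $\cC'$ cover $\RR^l$, and put
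\[
h_n(x)=2^{1-n}|x|+\sum_{\ee}\sum_{\cN}\big(\psi_n(x)+\psi_n(-x)\big).
\]
These are support functions of decreasing bodies contained in $(c_l\delta+2^{1-n})B$, with $c_l$ depending only on $l$. By \eqref{jump}, they satisfy \eqref{caps} for all large $n$. Hence $R(\omega)\le c_l\delta$. \qed

\subsection{Proof of Theorem \ref{converse}}

By Proposition~\ref{key}, we can fix $\ee$ such that the $U_k$ are unbounded for every $\epsilon\in(0,1]$. Let $\cC^*=\{y:y\cdot x\ge0\text{ for all }x\in\cC\}$. Since $2\,\ee\cdot m\ge\sqrt3|m|$ on $\Gamma$, the series $W$ converges uniformly on a neighborhood of $\{\Im x\in\cC^*+\delta B\}$.

\smallskip
(a) Choose $\epsilon$ so that $|W|\le\ep/2$ on that set. For $t>0$ let
\[
Y_t=(\cC^*-t\ee)\cap(t\ee-\cC^*),\qquad\Psi_t(x)=W(x+it\ee)+W(-x+it\ee).
\]
Then $Y_t$ is a body with interior points, $\Psi_t$ is real analytic, and $\|\Psi_t\|_{Y_t+\delta B}\le\ep$. Suppose that for every $t$ there is a solution $u_t$ of the kind excluded in (a). Replacing $u_t$ by $u_t(\cdot-c)-c$, where $c=\avg{u_t}$ is real, we may assume $\avg{u_t}=0$.

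The function $v_t(\theta)=u_t(\theta-it\ee)$ is defined for $y=\Im\theta$ in the interior of $\cC^*\cap(2t\ee-\cC^*)$. It solves \eqref{EL} with the potential $W(x)+W(-x+2it\ee)$. For unit vectors $m\in\cC$, the harmonic function $m\cdot(y+\Im v_t)+\delta$ is non-negative, and its average on the torus $\Im\theta=y$ is $m\cdot y+\delta$. As $\cC$ spans $\RR^l$,
\begin{equation}\label{L1}
\int_{\TT^l}|\Im v_t(x+iy)|\,dx\le C(|y|+\delta).
\end{equation}
Interior estimates for harmonic functions and the Cauchy--Riemann equations now bound $Dv_t$ on compact sets, uniformly in $t$. Since $\avg{v_t}=0$, the same holds for $v_t$.

Along a sequence $t\to\infty$, the $v_t$ therefore converge on the tube over the interior of $\cC^*$. The limit $u$ has zero average, solves \eqref{EL} with $\Psi=W$, and satisfies \eqref{L1}. Taking Fourier coefficients of $\Im u$, we get
\[
\big|\hat u_ke^{-k\cdot y}-\overline{\hat u_{-k}}\,e^{k\cdot y}\big|\le C(|y|+\delta),\qquad y\in\operatorname{int}\cC^* .
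\]
If $k\notin\cC$, let $y\to\infty$ along a ray on which $k\cdot y<0$; this gives $\hat u_k=0$. If $k\in\Gamma$, then $\hat u_{-k}=0$, and letting $y\to0$ gives $|\hat u_k|\le C\delta$. So $U_k=i\hat u_k$ is a bounded solution of \eqref{rec}, which is a contradiction.

\smallskip
(b) Take $W$ with $\epsilon=1$, and set
\[
\Psi_1(x)=W(x)+W(-x),\qquad\Psi_2(x)=-i\big(W(x)-W(-x)\big).
\]
Suppose that there is an analytic solution. Extend it to complex $t$ and put $(t_1,t_2)=(z/2,iz/2)$. We obtain solutions $u_z$ for the potential $zW$, holomorphic in $(z,\theta)$ near $\{0\}\times\TT^l$, with $u_0=0$. After a small complex translation as above, $\avg{u_z}=0$.

By induction on the order, using \eqref{EL} and non-resonance, every Taylor coefficient of $u_z$ in $z$ has its Fourier modes in $\Gamma$. For small $z>0$, the Fourier coefficients of $iu_z$ are thus a bounded solution of \eqref{rec} with $\epsilon=z$. This is again a contradiction. \qed

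\section{Applications}\label{sec:appl}

We now identify frequencies to which Theorem~\ref{existence} applies with arbitrarily small loss.

\subsection{Bruno and weak Bryuno vectors}

\begin{pro}\label{pro:bruno}
If \eqref{bruno} holds, then $R(\omega)=0$. If $l=1$ and \eqref{bruno} fails, then $R(\omega)=\infty$.
\end{pro}

\begin{proof}
Let $Q_n=\inf\{|k|:k\in S_n\}$, let $\ell_m$ be the maximum in \eqref{bruno}, and let $s_m=\sum_{Q_n\le2^m}2^n$. Then $s_m\le2\ell_m$ and $\ell_m\le1+2s_m$. Exchanging the sums, we see that \eqref{bruno} is equivalent to $\sum2^n/Q_n<\infty$. In that case the balls of radius $\sum_{j\ge n}2^j/Q_j$ satisfy \eqref{caps}. If $l=1$, every body is a ball, so \eqref{caps} forces this series to converge.
\end{proof}

The weak Bryuno condition of \cite{AC} for $\omega/2\pi$ provides, for each $\rho>0$, a decreasing sequence of domains. The support functions $g_m\le\rho|\cdot|$ of their convex hulls satisfy
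\begin{equation}\label{bysize}
g_m(k)-g_{m+1}(k)\ge L(k)\qquad\text{for }2^m<|k|_\infty\le2^{m+1},\ m\text{ large}.
\end{equation}

\begin{pro}\label{weak}
If decreasing support functions $g_m\le\rho|\cdot|$ satisfy \eqref{bysize}, then $R(\omega)\le2l\rho$. In particular, weak Bryuno vectors have $R(\omega)=0$.
\end{pro}

\begin{proof}
We have $L(k)\le\rho|k|$ for large $k$. So, for large $n$, the elements of $S_n'$ satisfy $2^{n/2}<|k|_\infty<4^n$. For each sequence $\cN$ of Lemma~\ref{sparse}, put $h_n=g_{\lfloor\bar n/2\rfloor}$, where $\bar n$ is the least element of $\cN$ with $\bar n\ge n$. For large $n\in\cN$ the next element exceeds $4n+2$, so $h_n-h_{n+1}\ge2^n$ on $S'_n$. Add these $2l$ sequences and $2^{1-n}|\cdot|$.
\end{proof}

\subsection{Tori whose frequency is not Bruno}\label{sec:example}

For $l=2$, the next result also follows from \cite{AC} and Proposition~\ref{weak}. We give a direct proof in all dimensions. As in \cite{AC}, the resonances come in blocks with well separated directions.

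\begin{pro}
For $l\ge2$, the vectors which satisfy $R(\omega)=0$ and violate \eqref{bruno} are dense in $\RR^l$.
\end{pro}

\begin{proof}
Divide the indices $j\ge1$ into consecutive blocks, the $i$-th of length $M_i=\lfloor i^{1/3}\rfloor$. Put $b_j=i^{-4/3}$ on block $i$, so that $\sum b_j=\infty$. Start from any Diophantine $\omega_0$, and let $\mathcal F$ be the finite set where its function $L$ satisfies $L(k)\ge|k|^{1/2}$.

We construct Diophantine vectors $\omega_j$ and rapidly growing primitive vectors $k_j$, such that the lines $\RR k_j$ of block $i$ make angles at least $1/M_i$ with each other. Define $n_j$ by $2^{n_j}\le b_j|k_j|<2^{n_j+1}$. We require the following of the function $L$ of $\omega_j$:
\begin{enumerate}
\item[(i)] $1.4<2^{-n_s}L(mk_s)<1.6$ for $s\le j$ and $0<|m|\le|k_s|^2$;
\item[(ii)] $L(k)<|k|^{1/2}$ for all other $k\notin\mathcal F$.
\end{enumerate}

Suppose that $\omega_{j-1}$ has been found, with Diophantine exponent $\nu$. Take $k_j$ primitive, close to a prescribed direction, with $Q=|k_j|$ large. Let $p=\lfloor\exp(1.5\cdot2^{n_j})\rfloor$. The union of hyperplanes
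\[
\{\omega:\ k_j\cdot\omega/2\pi\in\ZZ+(p+\sqrt2)^{-1}\}
\]
contains an $(l-1)$-dimensional disc of radius $1/Q$ lying within $5/Q$ of $\omega_{j-1}$. We examine three kinds of modes for $\omega$ in this disc, as $Q\to\infty$.

If $|k|\le Q^{1/(\nu+2)}$, then $L(k)$ differs from its value at $\omega_{j-1}$ by $o(1)$, uniformly. So (i) for $s<j$, and (ii) for these $k$, persist.

Let $k=mk_j$. If $|m|\le Q^2$, then $L(k)=\log p+O(\log Q)$, which gives (i). For all $m\ne0$, the distance from $m/(p+\sqrt2)$ to $\ZZ$ is at least $c/(p|m|)$, because $\sqrt2$ is badly approximable. This gives (ii) when $|m|>Q^2$.

If $k$ is not parallel to $k_j$, its component orthogonal to $k_j$ has length at least $1/Q$. So the proportion of the disc on which $L(k)\ge T$ is $O(Q^2e^{-T})$. Take $T=|k|^{1/2}$ and sum over $|k|>Q^{1/(\nu+2)}$: condition (ii) fails only on a proportion $o(1)$ of the disc. Taking instead $T=(l+1)\log|k|$, the Borel--Cantelli lemma shows that almost every point of the disc is Diophantine. Hence $\omega_j$ exists.

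If the $|k_j|$ grow fast enough, the $\omega_j$ converge to a vector $\omega$ as close to $\omega_0$ as we wish. It satisfies (i) and (ii) with non-strict inequalities. It is non-resonant, since a resonance would make $L$ infinite on an infinite set. As $L(k_j)\ge b_j|k_j|/2$, the sum \eqref{bruno} is at least $\sum b_j/4=\infty$.

It remains to show that $R(\omega)=0$. For large $n$, the set $S_n'$ is empty unless $n=n_j$, and then it consists of multiples of $k_j$. Fix $\rho>0$ and put $\rho_i=\rho+\sum_{s\ge i}s^{-4/3}$. Begin block $i$ with the ball $\rho_iB$. At the step $n=n_j$, intersect the current body with the slab $\{y:|y\cdot k_j|\le\rho_{i+1}|k_j|\}$. At the last step of the block, pass to $\rho_{i+1}B$ instead.

For large $i$ we have $\rho_i\cos(1/M_i)\le\rho_{i+1}$, since $i^{-4/3}=o(M_i^{-2})$. So the point $\rho_ik_j/|k_j|$ survives the earlier cuts of its block. The support function at $k_j$ therefore drops by $b_j|k_j|\ge2^{n_j}$ at the step $n_j$. After adding $2^{1-n}B$, we have \eqref{caps} for all large $n$. Thus $R(\omega)\le\rho$ for every $\rho>0$.
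\end{proof}

\end{document}
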